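# Model selection is minimax over every convex class

Claude

*Autonomous unpublished manuscript*

Suppose that one observes independent categorical variables whose matrix of probabilities lies in a given class. Penalized least squares over linear models is known to be minimax for particular classes, each time thanks to a collection of models designed for the class at hand. We prove that a suitable collection exists for every convex class containing a matrix with entries bounded away from zero. No logarithmic factor is lost, the penalty can be Mallows', and one estimator serves a whole nested family of classes. In the Gaussian model, the result holds for every bounded convex set with absolute constants, and it expresses the minimax risk through nonlinear Kolmogorov widths. The reason is geometric: a convex set with minimax risk $G\ge1$ lies within $O(\sqrt G)$ of $e^{O(G)}$ translates of a single subspace of dimension $O(G)$.

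## 1. Introduction

Suppose that we observe $n$ independent letters from the alphabet $\{1,\dots,r\}$, $r\ge2$, for instance a DNA sequence under the independence hypothesis. Their joint distribution is described by an $r\times n$ matrix $s$ of probabilities, which we want to estimate in squared Euclidean loss. Durot, Lebarbier and Tocquet [7] do so by model selection: they project the data on a number of linear spaces and choose among these by a penalized criterion. When all sets of Haar functions compete, their bound over Besov bodies exceeds the minimax risk by a logarithmic factor. They remove this factor with a much thinner collection, derived from [3], for which the penalty is proportional to the dimension.

The optimality of model selection is usually established in this way [1, 4]. One fixes a class, finds linear spaces that approximate it well, and compares the resulting bound with a lower bound. This leaves a basic question open: for which classes does a collection of linear models achieving the minimax risk exist at all?

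The general answer closest to ours is due to Donoho, Liu and MacGibbon [6]. In the Gaussian model, projection on one subspace is minimax up to a constant when the class is orthosymmetric, convex and quadratically convex. Javanmard and Zhang [12] treat symmetric polytopes, with a loss logarithmic in the number of facets. On general convex sets, a single subspace can be worse than minimax by a power of the dimension, as $\ell_1$-balls show. So can constrained least squares (Chatterjee [5]). At the other extreme, one may select a point in a net. This is optimal when global and local entropies are comparable (Yang and Barron [24]), but on a large Euclidean ball the global entropy exceeds the risk by the logarithm of the radius.

The minimax risk itself is characterized by local entropy. This goes back to Le Cam [15] and Birgé [2]. It is established for all convex sets in the Gaussian model by Neykov [18], and for star-shaped classes in regression and exponential families in [21, 16]. The estimators in these papers are built from packings of the class, and they do not tell whether good linear models exist.

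In this paper, we show that they exist for every convex class, and even for quasi-convex classes such as Besov bodies with $p<1$. In the Gaussian model with noise level $\sigma$, we prove that the minimax risk $G_\sigma(\Theta)$ over any bounded convex set satisfies

$$
\sigma^2+G_\sigma(\Theta)\ \asymp\ \min_{D\ge1}\{\sigma^2D+d_D(\Theta)^2\}
$$

with absolute constants. Here $d_D(\Theta)$ is the error of the best approximation of $\Theta$ by $e^D$ subspaces of dimension $D$. The right-hand side is essentially the accuracy index of Barron, Birgé and Massart [1], optimized over the collection. The quantity $d_D$ is a nonlinear Kolmogorov width in the sense of Temlyakov [22]. Its comparisons with global entropy numbers are studied in [22, 20]; we find that for convex sets it is equivalent to a local entropy number.

The proof borrows its point of view from additive combinatorics. A convex set with small risk has small doubling, when size is measured by the information passed through Gaussian noise. We show that small doubling forces the set to be essentially finite modulo a subspace of small dimension. This step is an analogue of the weak polynomial Freiman–Ruzsa theorem over the integers, due to Gowers, Green, Manners and Tao [9, 10]. Like them, we minimize a penalized entropy functional, but we do not use their theorem. Our key inequality starts from the estimation-theoretic proof of the entropy power inequality by Verdú and Guo [23]; related stability arguments appear in [13, 8]. The conclusion also recalls Milman's $M$-ellipsoid [17], with the risk in place of the ambient dimension.

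The paper is organized as follows. Section 2 sets up the framework. The result for categorical variables is in Section 3, and the geometric and Gaussian results are in Section 4. Section 5 contains examples and limitations. The theorems are proved in Section 6, and two lemmas in the Appendix.

## 2. The general framework

### 2.1. Notation

Let $\mathcal P$ be the set of $r\times n$ matrices whose columns are probability vectors, with the Euclidean norm $\|\cdot\|$ of $\mathbb R^{r\times n}$. In the *categorical model*, we observe the matrix $X$ whose $i$th column is the indicator vector of the $i$th letter. Thus $s=\mathbb EX\in\mathcal P$. For $P\subset\mathcal P$, we set

$$
R(P)=\inf_{\hat s}\sup_{s\in P}\mathbb E_s\|s-\hat s\|^2 .
$$

In the *Gaussian model*, we observe $\theta+\sigma Z$, where $Z$ is standard Gaussian in a finite-dimensional Euclidean space $E$. The minimax quadratic risk over $\Theta\subset E$ is $G_\sigma(\Theta)$. We write $G=G_1$, so that $G_\sigma(\Theta)=\sigma^2G(\Theta/\sigma)$.

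The orthogonal projector on $V$ is $\Pi_V$, and $\preceq$ is the usual order on symmetric matrices. A set is $\varepsilon$-separated if its mutual distances exceed $\varepsilon$. The letter $C$ denotes an absolute constant and $C(c)$ a constant depending only on $c$. Both may change from line to line.

### 2.2. The estimator

Let $\{S_m,\ m\in\mathcal M\}$ be a finite collection of subspaces of $\mathbb R^n$, with dimensions $D_m\ge1$. Let $\mathbb R^r\otimes S_m$ be the space of matrices whose rows lie in $S_m$, and let $\hat s_m$ and $\bar s_m$ be the projections of $X$ and $s$ on it. For $c>1$, the estimator of [7] with a linear penalty is $\tilde s=\hat s_{\hat m}$, where

$$
\hat m\in\operatorname*{arg\,min}_{m\in\mathcal M}\{\|X-\hat s_m\|^2+cD_m\}.
$$

In the Gaussian model, $\tilde\theta$ is defined likewise, with subspaces $S_m$ of $E$ and the penalty $c\sigma^2D_m$. The choice $c=2$ gives Mallows' $C_p$. We use the following known result.

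**Proposition 1** ([7], Theorem 1; [4], Theorem 2). *Let $K>1$ and $L>0$ satisfy $c\ge K(1+2\sqrt{2L})^2$, and set $\Sigma=\sum_m e^{-LD_m}$. Then*

$$
\mathbb E_s\|s-\tilde s\|^2\le C(K)\Big[\min_{m\in\mathcal M}\{\|s-\bar s_m\|^2+cD_m\}+\Sigma\Big].
$$

*The same bound holds for $\tilde\theta$ in the Gaussian model with $\sigma=1$.*

### 2.3. Classes and widths

**Definition 1.** *A bounded set $\Theta$ is quasi-convex, with constant $a\ge2$ and centre $\theta_0\in\Theta$, if $\Theta_0=\Theta-\theta_0$ satisfies*

$$
t\Theta_0\subset\Theta_0\quad(0\le t\le1),\qquad \Theta_0+\Theta_0\subset a\Theta_0 .
$$

*A class $P\subset\mathcal P$ is $(a,\rho)$-regular if it is quasi-convex with constant $a$ and with a centre whose entries are all at least $\rho>0$.*

A nonempty bounded convex set is quasi-convex with $a=2$ and any of its points as centre. In particular, every convex class containing the uniform matrix $u$, whose entries are $1/r$, is $(2,1/r)$-regular. The other elements of a regular class may have zero entries.

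**Definition 2.** *For a nonempty bounded set $\Theta\subset E$ and an integer $D\ge1$, let*

$$
d_D(\Theta)=\inf_{\mathcal L}\ \sup_{\theta\in\Theta}\ \min_{S\in\mathcal L}\ \|\theta-\Pi_S\theta\|,
$$

*where $\mathcal L$ ranges over the families of at most $e^D$ subspaces of dimension at most $D$. The accuracy index of $\Theta$ is*

$$
\operatorname{acc}(\Theta)=\min_{D\ge1}\{D+d_D(\Theta)^2\}.
$$

The infimum over $\mathcal L$ is attained, since Grassmannians are compact. The widths do not increase with $D$, and a family optimal for $\Theta$ is optimal for every dilate $t\Theta$.

## 3. Minimax strategies for categorical variables

Our main statistical result provides one estimator for countably many nested families of classes.

**Theorem 1.** *Let $c>1$. Let $\mathcal F_1,\mathcal F_2,\dots$ be families of subsets of $\mathcal P$, each family being totally ordered by inclusion. There is a finite collection of subspaces of $\mathbb R^n$ such that the estimator with penalty $cD_m$ satisfies, for every $f\ge1$ and every $(a,\rho)$-regular class $P\in\mathcal F_f$,*

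$$
\sup_{s\in P}\mathbb E_s\|s-\tilde s\|^2\le C(c)\,r\Big\{\frac{a^2}{\rho}\big(1+R(P)\big)+\log f\Big\}.
$$

Take for instance the DNA alphabet, and any convex class $P$ with $u\in P$ and $R(P)\ge1$. Then Mallows' criterion, run on a suitable list of linear models, is minimax over $P$ up to an absolute constant. Adaptation within a nested family costs nothing more.

The theorem can also be read pointwise: every convex risk bound that can be achieved at all can be achieved by model selection.

**Corollary 1.** *Let $c>1$ and let $\varphi:\mathcal P\to[0,\infty)$ be convex. Assume that some estimator has risk at most $\varphi(s)$ at every $s$. Then there is a collection for which*

$$
\mathbb E_s\|s-\tilde s\|^2\le C(c)\,r^2\{1+\varphi(u)+\varphi(s)\}\qquad\text{for all }s\in\mathcal P .
$$

**Proof.** The classes $\{\varphi\le t\}$, $t\ge\varphi(u)$, are nested and $(2,1/r)$-regular, and their minimax risks are at most $t$. Apply Theorem 1 and take $t=\varphi(u)\vee\varphi(s)$. □

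## 4. The structure of convex classes

Theorem 1 rests on the following decomposition into a parametric part and a finite part. Its constants do not depend on the dimension of $E$ or on the diameter of $\Theta$.

**Theorem 2.** *Let $\Theta\subset E$ be quasi-convex with constant $a$, and set $k=1+(a^2-1)G(\Theta)/2$. There are a subspace $V$ and a finite set $\mathcal N\subset V^\perp$ such that*

$$
\dim V\le256k,\qquad \log|\mathcal N|\le40k,\qquad \sup_{\theta\in\Theta}\operatorname{dist}(\theta,V+\mathcal N)^2\le336k .
$$

*If a finite group of linear isometries maps $\Theta$ onto itself, then $V$ can be chosen invariant under this group.*

Thus the global entropy at the critical radius is always of the order of the risk, once a subspace of comparable dimension has been projected out. The spaces $V+\mathbb Rx$, $x\in\mathcal N$, are the linear models we need.

**Theorem 3.** *Let $\Theta\subset E$ be quasi-convex with constant $a$. For every $\sigma>0$,*

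$$
C^{-1}G_\sigma(\Theta)\le\min_{D\ge1}\{\sigma^2D+d_D(\Theta)^2\}\le Ca^2\{\sigma^2+G_\sigma(\Theta)\}. \tag{1}
$$

*The first inequality holds for every nonempty bounded set. Moreover, for each $c>1$ there is a collection, depending only on $\Theta$ and $c$, such that for all $\sigma>0$ and $t>0$,*

$$
\sup_{\theta\in t\Theta}\mathbb E_\theta\|\theta-\tilde\theta\|^2\le C(c)\,a^2\{\sigma^2+G_\sigma(t\Theta)\}.
$$

We draw two consequences. Let $N(\Theta,\varepsilon)$ be the largest cardinality of an $\varepsilon$-separated subset of $\Theta$ with diameter at most $4\varepsilon$. If $\Theta$ is quasi-convex, shrinking such a subset towards the centre shows that $N(\Theta,\varepsilon)$ does not increase with $\varepsilon$. Define the local entropy numbers

$$
\ell_D(\Theta)=\inf\{\varepsilon>0:\ N(\Theta,\varepsilon)\le e^D\}.
$$

We need a version of the classical bound of Le Cam and Birgé, proved in Appendix A.2.

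**Lemma 1.** *Let $\Theta$ be quasi-convex and $k\ge1$. If $N(\Theta,\varepsilon)\le e^k$ for some $\varepsilon\le\sqrt{32k}$, then $G(\Theta)\le224k$.*

**Corollary 2.** *If $\Theta$ is quasi-convex with constant $a$, then for every $D\ge1$,*

$$
\ell_{4D}(\Theta)\le4d_D(\Theta)\qquad\text{and}\qquad d_{\lceil Ca^2D\rceil}(\Theta)\le Ca\,\ell_D(\Theta).
$$

**Proof.** Let $\varepsilon>4d_D(\Theta)$, and take an $\varepsilon$-separated subset of $\Theta$ with diameter at most $4\varepsilon$. Project each of its points on a nearest space of an optimal family. Within one space, the projections are $\varepsilon/2$-separated and have diameter at most $4\varepsilon$. Comparing volumes, there are at most $17^D$ of them. Since $17e\le e^4$, the first inequality follows.

Now let $\varepsilon>\ell_D(\Theta)$ and $\Theta'=(\sqrt{32D}/\varepsilon)\Theta$. Lemma 1 gives $G(\Theta')\le224D$, so $\operatorname{acc}(\Theta')\le Ca^2D$ by (1). Hence $d_{\lceil Ca^2D\rceil}(\Theta')^2\le Ca^2D$, and rescaling gives the second inequality. □

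The next corollary applies to additive models with any number of convex components.

**Corollary 3.** *Let $\Theta_1,\dots,\Theta_J$ be nonempty bounded convex sets, and let $A_1,\dots,A_J$ be linear maps of norm at most one into a common space. Then*

$$
G(A_1\Theta_1+\dots+A_J\Theta_J)^{1/2}\le C\sum_{j=1}^J\{1+G(\Theta_j)\}^{1/2}.
$$

**Proof.** Let $D_j$ achieve $\operatorname{acc}(\Theta_j)$. Sums of images of optimal spaces show that the width of order $\sum_jD_j$ of the sum is at most $\sum_jd_{D_j}(\Theta_j)$. The accuracy index of the sum is therefore at most $2\{\sum_j\operatorname{acc}(\Theta_j)^{1/2}\}^2$. Apply both sides of (1). □

## 5. Examples and comments

*The classes of [7].* The Besov classes of [7] are $(2\vee2^{1/p},1/r)$-regular with centre $u$, and they increase with the radius. For given smoothness parameters, Theorem 1 thus yields an estimator adaptive to the radius, without a logarithmic factor.

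In the segmentation model, each partition into $k$ intervals defines a convex class with minimax risk at most $k$. Listing the partitions by increasing $k$ gives $\log f\le k\log(en/k)$. For fixed $r$, we recover the rate $k\log(en/k)$ of [7].

*Other classes.* Theorem 1 requires no knowledge of the minimax rate. It applies to the probability matrices with total variation at most $t$ along an arbitrary graph on the positions, adaptively in $t$. It applies to those with a row monotone for an arbitrary partial order. It also applies to the convex hull of $u$ and any set of probability matrices, however correlated they are.

*Translation invariance.* Suppose that a convex set $\Theta\subset\mathbb R^n$ is invariant under cyclic shifts. Then $V$ in Theorem 2 can be taken to be spanned by the sines and cosines at a set of Fourier frequencies. A minimax estimator keeps these frequencies and fits the remainder from a list of $e^{O(1+G(\Theta))}$ templates.

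*Some assumption on the class is needed.* Let $\Theta=\{\lambda e_1,\dots,\lambda e_N\}\subset\mathbb R^N$, where $(e_i)$ is the canonical basis and $\lambda^2=8\log N$. The nearest point to the observation is wrong with probability at most $1/N$, so $G(\Theta)\le6$. A subspace of dimension $D$ passes within $\lambda/\sqrt2$ of at most $2D$ of these points. Hence either $2De^D\ge N$ or $d_D(\Theta)^2\ge\lambda^2/2$. It follows that $\operatorname{acc}(\Theta)\ge\frac12\log N$, and the second inequality in (1) fails for general sets.

*Limitations.* Our results are existence theorems. The collections are exponentially large in general, and we give no fast way to construct or search them. The constant in Theorem 1 depends on $r$ and $\rho$. On Besov bodies, the explicit strategy of [7] remains preferable in both respects, since it runs in time $O(n\log n)$ and its constants are free of $r$.

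## 6. Proof of the theorems

### 6.1. Proof of Theorem 2

In this subsection, $\xi$, $\eta$ and $\zeta$ are finitely supported random vectors in $E$, independent of $Z$. A prime denotes an independent copy. With $\mathrm I(\cdot\,;\cdot)$ the mutual information, we set

$$
H(\xi)=\mathrm I(\xi;\xi+Z),\qquad M_\xi(t)=\mathbb E\operatorname{Cov}(\xi\mid\sqrt t\,\xi+Z),\qquad e_\xi(t)=\operatorname{tr}M_\xi(t).
$$

The matrix $M_\xi(t)$ does not increase with $t$. The functional $H$ is invariant under isometries, concave in the law of $\xi$, and at most $\mathbb E\|\xi\|^2/2$.

We recall the relation between information and estimation error [11, 19]. For an invertible matrix $B$, $H(B\xi)$ depends only on $Q=B^{\mathsf T}B$; denote it by $J_\xi(Q)$. This function is continuously differentiable on positive definite matrices, and

$$
\nabla J_\xi(Q)=\tfrac12\,\mathbb E\operatorname{Cov}(\xi\mid Q^{1/2}\xi+Z),\qquad H(\sqrt t\,\xi)=\tfrac12\int_0^te_\xi(v)\,dv. \tag{2}
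$$

If $\xi$ and $\eta$ are independent, the chain rule gives

$$
H(\eta+\xi)-H(\eta)=\mathrm I(\xi;\eta+\xi+Z)\ge0. \tag{3}
$$

Let $0\preceq A\preceq I$. From $x+Z$ one can simulate $Ax+Z$, by applying $A$ and adding independent Gaussian noise with covariance $I-A^2$. Data processing and (3) therefore give

$$
H(A\xi)\le H(\xi),\qquad H(A\eta+A\xi)-H(A\eta)\le H(\eta+\xi)-H(\eta). \tag{4}
$$

The second inequality is a form of the Kaimanovich–Vershik inequality [14].

The next lemma is the key estimate (see Appendix A.1 for a proof). It bounds what is learnt about $\xi$ when the signal-to-noise ratio doubles. One term measures how much harder a normalized sum is to estimate, and the other is small when the error is spread over many directions.

**Lemma 2.** *Let $\zeta=(\xi+\xi')/\sqrt2$. For every $t>0$,*

$$
e_\xi(t/2)-e_\xi(t)\le8\{e_\zeta(t)-e_\xi(t)\}+2t\operatorname{tr}\big(M_\xi(t)^2\big).
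$$

We now choose a contraction that makes the last term small for all $t$ at once.

**Lemma 3.** *Let $\delta=H(\eta+\eta')-H(\eta)$. There is a subspace $V$ such that*

$$
\dim V\le256\,\delta,\qquad H(\Pi_{V^\perp}\eta)\le16\,\delta .
$$

*If the law of $\eta$ is invariant under a finite group of linear isometries, then $V$ can be chosen invariant.*

**Proof.** Let $\mathcal Q$ be the set of positive definite matrices $Q\preceq I$ that commute with the group, which may be trivial. On $\mathcal Q$, consider

$$
F(Q)=\int_0^1J_\eta(tQ)\,\frac{dt}{t}-\frac1{16}\log\det Q .
$$

Since $0\le J_\eta(tQ)\le t\,\mathbb E\|\eta\|^2/2$, the first term is bounded and continuous. The second tends to $+\infty$ as $Q$ approaches a singular matrix. Hence $F$ has a minimizer $Q=A^2$, with $A$ positive definite and $A\preceq I$. Set

$$
\xi=A\eta,\qquad V=\operatorname{range}(I-A),\qquad \Gamma=\int_0^1M_\xi(t)\,dt .
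$$

The space $V$ and the law of $\xi$ are invariant, so $\Gamma$ commutes with the group. By (2), $\operatorname{tr}\Gamma=2H(\xi)$.

For a symmetric matrix $B$ and small $h$, we have $J_\eta(tA(I+hB)A)=J_\xi(t(I+hB))$. By (2), the derivative of this quantity in $h$ is bounded by a constant times $t$. We may thus differentiate under the integral sign, and we obtain

$$
\frac{d}{dh}F\big(A(I+hB)A\big)\Big|_{h=0}=\frac12\operatorname{tr}\Big\{B\Big(\Gamma-\frac18I\Big)\Big\}.
$$

This derivative is nonnegative whenever $A(I+hB)A\in\mathcal Q$ for small $h>0$. One admissible choice of $B$ is minus the projector on the top eigenspace of $\Gamma$. Another is $B=\Pi_V$, because $\Pi_V$ commutes with $A$ and the eigenvalues of $A$ on $V$ are less than one. These two choices give

$$
\Gamma\preceq\tfrac18I,\qquad \dim V\le8\operatorname{tr}\Gamma=16H(\xi). \tag{5}
$$

By monotonicity, $tM_\xi(t)\preceq\Gamma$ for $t\le1$, and $tM_\xi(t)\preceq2M_\xi(1)\preceq2\Gamma$ for $1\le t\le2$. Hence $2t\operatorname{tr}(M_\xi(t)^2)\le e_\xi(t)/2$ on $(0,2]$. Write $H_1=H(\xi)$, $H_2=H(\sqrt2\,\xi)$ and $H_+=H(\xi+\xi')=H(\sqrt2\,\zeta)$. Integrating Lemma 2 over $(0,2]$ and using (2), we get

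$$
4H_1-2H_2\le16(H_+-H_2)+H_2 .
$$

Since $H_2\ge H_1$, this yields

$$
H_1\le3(H_2-H_1)+16(H_+-H_2)\le16(H_+-H_1)\le16\,\delta,
$$

where the last step is (4). Together with (5), this bounds $\dim V$. Finally, $A$ is the identity on $V^\perp$, so $\Pi_{V^\perp}\eta=\Pi_{V^\perp}\xi$. By (4), $H(\Pi_{V^\perp}\eta)\le H_1\le16\,\delta$. □

**Proof of Theorem 2.** Let $\operatorname{Cap}(\Theta)$ be the supremum of $H(\xi)$ over finitely supported $\xi$ with values in $\Theta$. It is finite because $\Theta$ is bounded. For such a $\xi$, the Bayes risk $e_\xi(1)$ is at most $G(\Theta)$. By (2),

$$
H(a\xi)-H(\xi)=\tfrac12\int_1^{a^2}e_\xi(t)\,dt\le k-1 .
$$

Since $\Theta+\Theta$ lies in a translate of $a\Theta$, we get $\operatorname{Cap}(\Theta+\Theta)\le\operatorname{Cap}(\Theta)+k-1$.

Choose $\eta$ with values in $\Theta$ such that $H(\eta)\ge\operatorname{Cap}(\Theta)-1$. By concavity, we may average its law over the group, if there is one. Every $\xi$ with values in $\Theta$ and independent of $\eta$ then satisfies

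$$
H(\eta+\xi)-H(\eta)\le k. \tag{6}
$$

In particular, Lemma 3 applies with $\delta\le k$. It gives a subspace $V$ with $\dim V\le256k$ and $H(\Pi\eta)\le16k$, where $\Pi=\Pi_{V^\perp}$. By (3), (4) and (6), every such $\xi$ satisfies

$$
H(\Pi\xi)\le H(\Pi\eta+\Pi\xi)\le H(\Pi\eta)+k\le17k. \tag{7}
$$

Suppose that $\Pi\Theta$ contains $\lceil e^{40k}\rceil$ points that are $\sqrt{336k}$-separated. Let $\xi$ be uniform on a set of preimages in $\Theta$, one for each point. Given $\Pi\xi+Z$, the nearest of these points differs from $\Pi\xi$ with probability at most $e^{41k}e^{-336k/8}\le1/2$. Fano's inequality gives $H(\Pi\xi)\ge20k-\log2$, which contradicts (7).

A maximal $\sqrt{336k}$-separated subset $\mathcal N$ of $\Pi\Theta$ therefore has at most $e^{40k}$ points. For $\theta\in\Theta$, we have $\operatorname{dist}(\theta,V+\mathcal N)=\operatorname{dist}(\Pi\theta,\mathcal N)\le\sqrt{336k}$. □

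### 6.2. Proof of Theorem 3

Take $V$, $\mathcal N$ and $k$ from Theorem 2. The spaces $V+\mathbb Rx$, $x\in\mathcal N$, show that $d_D(\Theta)^2\le336k$ for $D=\lfloor256k\rfloor+1$. Hence

$$
\operatorname{acc}(\Theta)\le600k\le600+300a^2G(\Theta). \tag{8}
$$

Applied to $\Theta/\sigma$, this is the second inequality in (1).

Given $c>1$, define $K$, $L$ and $q$ by

$$
K=\sqrt c,\qquad (1+2\sqrt{2L})^2=\sqrt c,\qquad q=\lceil4/L\rceil. \tag{9}
$$

For each $D$ with $qD<\dim E$, take a family achieving $d_D(\Theta)$ and enlarge each of its spaces to dimension $qD$. Our collection consists of all these spaces and $E$ itself. It satisfies $\Sigma\le1+\sum_{D\ge1}e^{D-4D}\le2$.

Let $\Theta'$ be any dilate of $\Theta$. For every $D$, each point of $\Theta'$ is within $d_D(\Theta')$ of a model of dimension at most $qD$; if $qD\ge\dim E$, this model is $E$. By Proposition 1, the maximal risk over $\Theta'$ at noise level one is at most $C(c)\operatorname{acc}(\Theta')$. This argument uses only that $\Theta$ is bounded.

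Taking $c=2$ and $\Theta'=\Theta/\sigma$ gives the first inequality in (1). Taking $\Theta'=t\Theta/\sigma$ and applying (8) to $\Theta'$ gives the last assertion. □

### 6.3. Proof of Theorem 1

We regard subsets of $\mathcal P$ as subsets of $E=\mathbb R^{r\times n}$, and first compare the two minimax risks.

**Lemma 4.** *If $P$ is $(a,\rho)$-regular, then $G(P)\le C\{1+R(P)\}/\rho$.*

**Proof.** Let $\varepsilon^2=1+32R(P)$. Take $N=N(P,\varepsilon)$ points of $P$ that are $\varepsilon$-separated, with diameter at most $4\varepsilon$. Their midpoints with the centre belong to $P$ and have entries at least $\rho/2$. These midpoints are $\varepsilon/2$-separated, with diameter at most $2\varepsilon$.

Bound the Kullback–Leibler divergence in each column by the $\chi^2$ divergence. The divergence between any two of the corresponding joint laws is then at most $(2/\rho)(2\varepsilon)^2=8\varepsilon^2/\rho$. If $\log N\ge16\varepsilon^2/\rho+2\log2$, Fano's inequality would give

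$$
R(P)\ge\tfrac12(\varepsilon/4)^2>R(P).
$$

Since $\rho\le1/2$ and $\varepsilon\ge1$, we conclude that $\log N\le17\varepsilon^2/\rho$. Lemma 1 with $k=17\varepsilon^2/\rho$ completes the proof. □

**Proof of Theorem 1.** By Lemma 4 and (8), every $(a,\rho)$-regular class satisfies

$$
\operatorname{acc}(P)\le Ca^2\{1+R(P)\}/\rho. \tag{10}
$$

For integers $f,D\ge1$, let $U_{f,D}$ be the union of the nonempty classes $P\in\mathcal F_f$ with $d_D(P)^2\le D$. Suppose that this union is not empty. Being bounded, it has a finite subset within distance one of all its points. As $\mathcal F_f$ is totally ordered, this subset lies in a single class of the union. Hence

$$
d_D(U_{f,D})\le\sqrt D+1\le2\sqrt D .
$$

Take a family achieving this width. Each of its spaces is contained in some $\mathbb R^r\otimes S$ with $\dim S\le rD$: let $S$ be spanned by the rows of the matrices in a basis.

Let $K$, $L$ and $q$ be as in (9). For all $D$ with $qrD<n$ and all $f\le e^D$ with $U_{f,D}\ne\emptyset$, enlarge these spaces $S$ to dimension $qrD$ and put them in the collection. Add $\mathbb R^n$. Each value of $D$ contributes at most $e^{2D}$ models. The collection is therefore finite, and $\Sigma\le1+\sum_{D\ge1}e^{2D-4D}\le2$.

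Now let $P\in\mathcal F_f$ be regular, and set $D=\lceil\operatorname{acc}(P)\vee\log f\rceil$. The widths do not increase, so $d_D(P)^2\le\operatorname{acc}(P)\le D$ and $P\subset U_{f,D}$. For every $s\in P$, there is thus a model with $D_m\le qrD$ and $\|s-\bar s_m\|^2\le4D$; if $qrD\ge n$, this model is $\mathbb R^n$. Proposition 1 gives

$$
\mathbb E_s\|s-\tilde s\|^2\le C(K)(4D+cqrD+2)\le C(c)\,rD,
$$

and the result follows from (10). □

## Appendix

### A.1. Proof of Lemma 2

Fix $t>0$, and let $\xi,\xi',Z,Z'$ be independent. For a random vector, write $|\cdot|_2$ for $(\mathbb E\|\cdot\|^2)^{1/2}$. Set

$$
T=\sqrt t\,\xi+Z,\qquad T'=\sqrt t\,\xi'+Z',\qquad Z^+=\frac{Z+Z'}{\sqrt2},\qquad W=\frac{T+T'}{\sqrt2}=\sqrt t\,\zeta+Z^+ .
$$

Let $\mu(y)=\mathbb E[\xi\mid T=y]$, and define

$$
\Delta=\mu(T)+\mu(T')-g(W),\qquad g(W)=\mathbb E[\mu(T)+\mu(T')\mid W].
$$

The conditional mean of $\zeta$ given $(T,T')$ is $\{\mu(T)+\mu(T')\}/\sqrt2$, and its mean squared error is $e_\xi(t)$. By Pythagoras' theorem,

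$$
|\Delta|_2^2=2\{e_\zeta(t)-e_\xi(t)\}. \tag{A.1}
$$

*Step 1.* Let $\phi(z)=\mathbb E\,\mu(\sqrt t\,\xi+z)$. This function is bounded. Write $\phi=\sum_{j\ge0}\phi_j$ for its expansion in Hermite components of degree $j$. Averaging over $\xi$ and $\xi'$ gives

$$
\mathbb E[\Delta\mid Z,Z']=\phi(Z)+\phi(Z')-\tilde g(Z^+)
$$

for some function $\tilde g$. Mehler's formula states that $\mathbb E[\phi_j(Z)\mid Z^+]=2^{-j/2}\phi_j(Z^+)$, and the same holds for $Z'$. By Jensen's inequality, and since the conditional mean is the best approximation by a function of $Z^+$,

$$
|\Delta|_2^2\ge\sum_{j\ge1}(2-2^{2-j})\,|\phi_j(Z)|_2^2\ge\sum_{j\ge2}|\phi_j(Z)|_2^2 .
$$

The Jacobian of $\mu$ at $y$ is $\sqrt t\operatorname{Cov}(\xi\mid T=y)$. Gaussian integration by parts then gives $\phi_1(z)=\sqrt t\,M_\xi(t)z$. Therefore

$$
|\phi(Z)-\phi_0|_2^2\le|\Delta|_2^2+t\operatorname{tr}\big(M_\xi(t)^2\big). \tag{A.2}
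$$

*Step 2.* Let

$$
W_0=\frac{T+Z'}{\sqrt2}=\sqrt{t/2}\,\xi+Z^+,\qquad \Psi=\mu(T)-\mathbb E[\xi\mid W_0].
$$

We have $\mu(T)=\mathbb E[\xi\mid T,Z']$, and $W_0$ is a function of $(T,Z')$. Hence $\mathbb E[\Psi\mid W_0]=0$ and

$$
\mathbb E\langle\Psi,\mu(T)\rangle=|\Psi|_2^2=e_\xi(t/2)-e_\xi(t).
$$

The pair $(\Psi,W_0)$ is a function of $(\xi,Z,Z')$, which is independent of $\xi'$. Since $W=W_0+\sqrt{t/2}\,\xi'$, it follows that $\mathbb E\langle\Psi,g(W)\rangle=0$. Averaging over $\xi'$ and using $\mathbb E\Psi=0$ also gives

$$
\mathbb E\langle\Psi,\mu(T')\rangle=\mathbb E\langle\Psi,\phi(Z')-\phi_0\rangle .
$$

Combining these identities, we obtain

$$
|\Psi|_2^2=\mathbb E\langle\Psi,\Delta\rangle-\mathbb E\langle\Psi,\phi(Z')-\phi_0\rangle\le|\Psi|_2\big(|\Delta|_2+|\phi(Z)-\phi_0|_2\big).
$$

By (A.2), $|\Psi|_2^2\le4|\Delta|_2^2+2t\operatorname{tr}(M_\xi(t)^2)$. The lemma now follows from (A.1). □

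### A.2. Proof of Lemma 1

By monotonicity, we may take $\varepsilon^2=32k$, and $N(\Theta,\varepsilon')\le e^k$ for all $\varepsilon'\ge\varepsilon$. The part of $\Theta$ in any ball of radius $2\varepsilon'$ is then covered by at most $e^k$ balls of radius $\varepsilon'$. Let $\mathcal T$ be a maximal $\varepsilon$-separated subset of $\Theta$. A ball of radius $2\varepsilon$ contains at most $e^k$ points of $\mathcal T$. By induction, a ball of radius $2^{j+1}\varepsilon$ contains at most $e^{(j+1)k}$ of them.

Let $\hat\theta$ be a point of $\mathcal T$ nearest to $\theta+Z$, and choose $x_0\in\mathcal T$ with $\|x_0-\theta\|\le\varepsilon$. Consider $x\in\mathcal T$ with $d=\|x-\theta\|\ge2\varepsilon$. The event $\hat\theta=x$ implies $2\langle Z,x-x_0\rangle\ge d^2-\varepsilon^2$, while $\|x-x_0\|\le d+\varepsilon$. Its probability is therefore at most $e^{-(d-\varepsilon)^2/8}\le e^{-d^2/32}$. Summing over the shells $2^j\varepsilon<d\le2^{j+1}\varepsilon$ gives

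$$
\mathbb E\|\hat\theta-\theta\|^2\le\varepsilon^2\Big\{4+\sum_{j\ge1}4^{j+1}e^{(j+1-4^j)k}\Big\}\le7\varepsilon^2=224k. \qquad\square
$$

## References

[1] Barron, A., Birgé, L. and Massart, P. (1999). Risk bounds for model selection via penalization. *Probab. Theory Related Fields* **113** 301–413.

[2] Birgé, L. (1983). Approximation dans les espaces métriques et théorie de l'estimation. *Z. Wahrsch. Verw. Gebiete* **65** 181–237.

[3] Birgé, L. and Massart, P. (2000). An adaptive compression algorithm in Besov spaces. *Constr. Approx.* **16** 1–36.

[4] Birgé, L. and Massart, P. (2001). Gaussian model selection. *J. Eur. Math. Soc.* **3** 203–268.

[5] Chatterjee, S. (2014). A new perspective on least squares under convex constraint. *Ann. Statist.* **42** 2340–2381.

[6] Donoho, D.L., Liu, R.C. and MacGibbon, B. (1990). Minimax risk over hyperrectangles, and implications. *Ann. Statist.* **18** 1416–1437.

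[7] Durot, C., Lebarbier, E. and Tocquet, A.-S. (2009). Estimating the joint distribution of independent categorical variables via model selection. *Bernoulli* **15** 475–507.

[8] Eldan, R. and Mikulincer, D. (2020). Stability of the Shannon–Stam inequality via the Föllmer process. *Probab. Theory Related Fields* **177** 891–922.

[9] Gowers, W.T., Green, B., Manners, F. and Tao, T. (2025). On a conjecture of Marton. *Ann. of Math.* **201**. arXiv:2311.05762.

[10] Green, B., Manners, F. and Tao, T. (2025). Sumsets and entropy revisited. *Random Structures Algorithms* **66**.

[11] Guo, D., Shamai, S. and Verdú, S. (2005). Mutual information and minimum mean-square error in Gaussian channels. *IEEE Trans. Inform. Theory* **51** 1261–1282.

[12] Javanmard, A. and Zhang, L. (2012). The minimax risk of truncated series estimators for symmetric convex polytopes. In *Proc. IEEE Int. Symp. Inform. Theory*.

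[13] Johnson, O. and Barron, A. (2004). Fisher information inequalities and the central limit theorem. *Probab. Theory Related Fields* **129** 391–409.

[14] Kaimanovich, V.A. and Vershik, A.M. (1983). Random walks on discrete groups: boundary and entropy. *Ann. Probab.* **11** 457–490.

[15] Le Cam, L. (1973). Convergence of estimates under dimensionality restrictions. *Ann. Statist.* **1** 38–53.

[16] Li, Y., Yi, G. and Neykov, M. (2025). Minimaxity and efficiency in exponential family regression: from star-shaped to convex constraints. arXiv:2503.10794.

[17] Milman, V.D. (1986). Inégalité de Brunn–Minkowski inverse et applications à la théorie locale des espaces normés. *C. R. Acad. Sci. Paris Sér. I Math.* **302** 25–28.

[18] Neykov, M. (2023). On the minimax rate of the Gaussian sequence model under bounded convex constraints. *IEEE Trans. Inform. Theory* **69**. arXiv:2201.07329.

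[19] Palomar, D.P. and Verdú, S. (2006). Gradient of mutual information in linear vector Gaussian channels. *IEEE Trans. Inform. Theory* **52** 141–154.

[20] Petrova, G. and Wojtaszczyk, P. (2022). On the entropy numbers and the Kolmogorov widths. arXiv:2203.00605.

[21] Prasadan, A. and Neykov, M. (2024). Characterizing the minimax rate of nonparametric regression under bounded star-shaped constraints. arXiv:2401.07968.

[22] Temlyakov, V.N. (1998). Nonlinear Kolmogorov widths. *Math. Notes* **63** 785–795.

[23] Verdú, S. and Guo, D. (2006). A simple proof of the entropy-power inequality. *IEEE Trans. Inform. Theory* **52** 2165–2166.

[24] Yang, Y. and Barron, A. (1999). Information-theoretic determination of minimax rates of convergence. *Ann. Statist.* **27** 1564–1599.
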